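\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\An}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\EE}{\mathcal{E}}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Img}{Im}
\DeclareMathOperator{\dv}{div}

\title[Sums of squares over general ground fields]{Sums of squares over real closed, henselian and arbitrary ground fields}
\author{Claude}
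\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in a field of transcendence degree $n\geq1$ over any real closed field, archimedean or not, every sum of squares is a sum of $2n$ squares. The same bound holds for $\R((x_1,\dots,x_n))$ and other henselian fields. For every real field $k$ of finite Pythagoras number we show that $\liminf p_2(k(x_1,\dots,x_n))/n=2$, and we compute the largest level of a nonreal function field in $n$ variables over $k$ for a set of integers $n$ of density one.
\end{abstract}

\maketitle

\section*{Introduction}

Artin \cite{Artin} proved that a nonnegative polynomial over a real closed field is a sum of squares of rational functions. One would like to know how the number of squares grows with the number of variables, and to what extent the answer depends on the field of coefficients.

\begin{df}
The Pythagoras number $p_2(K)$ of a field $K$ is the smallest $g\leq\infty$ such that $g$ squares suffice to write each sum of squares in $K$. The level $s(K)$ of a nonreal field is the smallest number of squares with sum $-1$.
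\end{df}

Pfister \cite{Pfister} showed that $p_2(K)\leq 2^n$ if $K$ has transcendence degree $n$ over a real closed field. From \cite{CEP} one gets $p_2(\R(x_1,\dots,x_n))\geq n+2$ for $n\geq2$. Banecki and Kowalczyk \cite{BK}, whose paper was our starting point, carried both estimates over to regulous functions. Pfister's bound has been improved for polynomials of low degree \cite{Ben17,BW}. The general upper bounds in the literature are exponential over other ground fields as well. One has $2^{n-1}$ for $\R((x_1,\dots,x_n))$ by \cite{Ben20}, in answer to a problem from \cite{CDLR}, and $2^{n+1}$ for $\Q(x_1,\dots,x_n)$, $n\geq2$, by \cite{CTJ} and the conjectures of Milnor and Kato, which are now theorems. The recent proof of Lang's conjecture \cite{Beraldo} also leads to $2^n$.

We replace $2^n$ by $2n$ over every real closed field (Theorem \ref{rc}), and obtain the same bound over henselian local rings (Theorem \ref{hens}). The number of squares does not transfer formally from $\R$ to other real closed fields: the non-archimedean case is equivalent to a bound on the degrees (Corollary \ref{degree}). If $k$ is any real field with $p=p_2(k)<\infty$ and $K$ has transcendence degree $n$ over $k$, we prove (Theorem \ref{any}) that
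$$p_2(K)\leq 2^m\quad\text{whenever}\quad 2^m\geq 2n+2p+4,$$
and that $s(K)\leq 2n+2p+4$ if $K$ is nonreal. The coefficient $2$ cannot be lowered over any ground field (Proposition \ref{lower}).

All the upper bounds come from one topological criterion for isotropy, Theorem \ref{cube}. Its proof removes one variable at a time, at the price of two squares. It combines the theorems of Springer on odd degree extensions and of Witt on real curves \cite{Witt} with the technique of moving a real divisor by approximation, as in Br\"ocker \cite{Brocker}. The line bundle in Lemma \ref{witt} is the one familiar from Wiener--Hopf factorization. The use of a symmetric square in Section 4 was suggested by Rost's norm varieties \cite{Rost}.

Section 1 collects the tools, and Section 2 proves the isotropy criterion. Arbitrary ground fields are treated in Section 3, real closed and henselian ones in Section 4. The last section gives lower bounds and states what we leave open.

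\section{Preliminaries}

By a \emph{norm} we mean a nonzero sum of two squares. Put
$$[a_0,\dots,a_m]=\langle1,1\rangle\otimes\langle a_0,\dots,a_m\rangle .$$
This form depends only on the $a_j$ modulo norms, and its set of values is stable under multiplication by norms. We use \cite{Lam} for Pfister forms, Springer's theorems and the Cassels--Pfister subform theorem. Recall that isotropy \emph{specializes}: a quadratic form over a regular local ring with a nontrivial zero over the fraction field has one over the residue field.

For a real field $k$ let $H(k)$ be the ring of elements bounded by an integer in all orderings, and let $M(k)=\operatorname{Hom}(H(k),\R)$ be the compact space of real places \cite{Becker}. The ring $H(k)$ is a Pr\"ufer domain with fraction field $k$, and its image in $C(M(k),\R)$ is dense. An element which is positive on $M(k)$ is invertible in $H(k)$ and is a sum of squares. For topological dimension we refer to \cite{HW}.

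\begin{lemma}\label{dim}
If $k$ is countable and $p=p_2(k)<\infty$, then $\dim M(k)\leq p$.
\end{lemma}
\begin{proof}
It suffices to approximate each $h\in H(k)^{p+1}$ by nowhere vanishing maps. Some vector of $k^p\times0$ has the same length as $h$. Applying a reflection to the last basis vector, we find a unit vector $e\perp h$. Its entries lie in $H(k)$, and $|h+\epsilon e|^2\geq\epsilon^2$.
\end{proof}

\begin{df}
A base of a field $K$ is a subring $\Q\subset A\subset K$ with a set $M$ of homomorphisms $A\to\R$, of one of two types:
\begin{enumerate}
\item[(a)] $A=H(k)$ and $M=M(k)$, where $k\subset K$ is a countable real field with $p=p_2(k)<\infty$;
\item[(b)] $A$ is henselian local, its residue field is a real closed subfield of $\R$, and $M$ consists of the residue map.
\end{enumerate}
A model is the closure $W$ of a $K$-point in a projective space over $A$. We write $|W|$ for the compact space of pairs $(\xi,x)$ with $\xi\in M$ and $x\in W_\xi(\CC)$.
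\end{df}

Complex conjugation acts on $|W|$, and its fixed points are called \emph{real}. A real-valued function is \emph{odd} if conjugation changes its sign. Every maximal ideal of $A$ is the kernel of some $\xi\in M$. Hence a morphism of projective $A$-schemes with finite fibres on these spaces is finite. In type (a) a model is flat, so finitely presented \cite[I.3.4.7]{RG}. The $W_\xi$ then form a bounded family, of dimension at most $\operatorname{trdeg}(K/k)$. Zariski's main theorem \cite[Tag 05K0]{Stacks} gives the following.

\begin{lemma}\label{zmt}
Let $W\to V$ be a morphism from a model to a projective $A$-scheme, finite over an open set $U\subset V$. Then some model finite over $V$ coincides with $W$ over $U$. \qed
\end{lemma}

\begin{lemma}\label{gp}
Let $Z\subset\PP^N_\CC$ be locally closed and let $\phi_1,\dots,\phi_r$ be sections of $\OO_Z(l)$. The tuples of forms $(\alpha_1,\dots,\alpha_r)$ of degree $l$ such that $\{\alpha=\phi\}\subset Z$ has dimension greater than $\max(0,\dim Z-r)$ form a set of codimension greater than $l$.
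\end{lemma}
\begin{proof}
On an irreducible variety of positive dimension, the forms of degree $l$ restrict to a space of dimension greater than $l$. Impose the equations one at a time.
\end{proof}

If the data depend on a number of parameters independent of $l$, then for large $l$ a general tuple is good for all of them at once. For instance, no member of a general pencil of large degree contains a positive-dimensional variety from a given bounded family. General forms and general perturbations will always have rational coefficients.

The next lemma is a case of Bishop's form of the Stone--Weierstrass theorem \cite{Gamelin}.

\begin{lemma}\label{sw}
Let $B$ be a $\Q$-algebra of equivariant continuous complex functions on a compact space with involution. If $B$ separates points and its real-valued elements have finite joint level sets, then $B$ is dense among the equivariant continuous functions. \qed
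\end{lemma}

Call a compact invariant set $Z\subset|W|$ \emph{thin} if the quotients of forms over $A$ of equal degree, with denominator nonvanishing on $Z$, are dense in this sense. By Lemma \ref{sw}, the set of real points is thin. So is any compact invariant set lying over $M\times\PP^1(\R)^m$ under a finite morphism $W\to(\PP^1_A)^m$.

We say that $h\in K^*$ is \emph{even} on an open set $W^\circ\subset W$ if we are given an invertible subsheaf $\LL\subset K$ on $W^\circ$ with $h\LL^2=\OO$. The vectors $\eta\in\LL$ with $h\eta^2\leq0$ form an equivariant real line bundle $\Lambda_h$ on $|W^\circ|$. All its sections below are continuous and equivariant. Sections of $\Lambda_1$ are odd functions multiplied by $i$.

\begin{lemma}\label{coord}
Let $h$ be even on $W^\circ$, let $Z\subset|W^\circ|$ be thin, and let $\eta_1,\eta_2$ be equivariant continuous sections of $\LL$ on $Z$. Let $\mathcal F$ be a bounded family of irreducible positive-dimensional subvarieties of the $W_\xi$, each meeting $W^\circ$. Then there is $a\in K^*$ such that $a/h$ is a norm, $a$ is regular along $Z$ and arbitrarily close there to $h(\eta_1^2+\eta_2^2)$, and $a$ restricts to a nonconstant rational function on each member of $\mathcal F$.
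\end{lemma}
\begin{proof}
A twist of $\LL$ is generated by finitely many sections. Thus $\eta_j$ is approximated by $s_j/\beta$, where $s_j$ is a section of $\LL(l)$ and $\beta$ is a form of degree $l$ without zeros on $Z$. Multiplying by a power of $\beta$, we make $l$ large. After a general small perturbation of $s_1,s_2$, neither of $s_1\pm is_2$ vanishes identically on a member $C$ of $\mathcal F$. If $a=h(s_1^2+s_2^2)/\beta^2$ is constant or undefined on $C$, then $\beta|_C$ lies in a fixed line. A general small perturbation of $\beta$ excludes this for all $C$.
\end{proof}

Call $u\in K^*$ a \emph{positive unit} if $u-\epsilon$ and $u^{-1}-\epsilon$ are sums of squares for some rational $\epsilon>0$. If $K$ is nonreal, this is no condition. A positive unit is a morphism to $\PP^1$ on some model, with values in $(0,\infty)$ at all real points. Indeed, if $u=\epsilon+\sum h_i^2$, then $1/u$ is regular and nonnegative at the real points of the closure of $(1:h_1:h_2:\cdots)$, and the same applies to $u^{-1}$.

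\begin{lemma}\label{unit}
Suppose that $\dim W_\xi\leq n$ for all models. Then each nonzero sum of squares $f$ is a positive unit times a sum of $n+\dim M+1$ squares.
\end{lemma}
\begin{proof}
We may assume that $K$ is real. Let $f=\sum h_i^2$, and let $W$ be the closure of $(h_1:h_2:\cdots)$. Its set of real points has dimension at most $n+\dim M$. So $\OO(1)$ has $n+\dim M+1$ continuous real sections $x_j=\sum_i c_{ji}h_i$ without common zeros there. By approximation we take $c_{ji}$ in the $A$-algebra generated by the $h_ah_b/f$. Every real place of $K$ restricts on $A$ to an element of $M$; in type (b) this holds because elements with positive residue are squares. Hence $\sum x_j^2/f$ is finite and positive at every real place of $K$.
\end{proof}

\section{Isotropy over a cube}

This section is devoted to the following criterion.

\begin{thm}\label{cube}
Let $a_1,\dots,a_m\in K^*$ define a finite morphism from a model $W$ to $(\PP^1_A)^m$. Suppose that the preimage $\Gamma\subset|W|$ of $[0,\infty]^m$ carries a nowhere vanishing continuous odd function. Put $q=[1,a_1,\dots,a_m]$. Then $q\perp(p+1)\langle1\rangle$ is isotropic over $K$ in type (a), and $q$ is isotropic over $K$ in type (b).
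\end{thm}

\subsection{A universal equation}
We may assume $a_j\neq-1$. Put $x_j=a_j/(1+a_j)$. Then $\Gamma$ lies over $[0,1]^m$, and $a_j$ equals $x_j(1-x_j)$ up to a square. By Lemma \ref{sw} there is a regular function $\phi$ on the part of $W$ over $\operatorname{Spec}A[x]$ with $|1+\phi^2|<1/3$ on $\Gamma$. We claim that $1+\phi^2$ is a root of a polynomial
\begin{equation}\label{small}
G(t)=t^N+\sum_{i<N}c_i(x)t^i,\quad c_i\in A[x],\quad \sum|c_i|3^{N-i}<1\ \text{ on }M\times[0,1]^m .
\end{equation}
Let $\mathfrak a\subset A[x][t]$ be its ideal of relations, which contains a monic polynomial. At a point of $M\times[0,1]^m$, the ideal of $\R[t]$ generated by $\mathfrak a$ has all its zeros in $|t|<1/3$. For large $N$ it therefore contains a monic polynomial of degree $N$ satisfying the inequality. Division by a monic element of $\mathfrak a$ of degree $N$ shows that this polynomial is approximated by specializations of such elements. The inequality is open, convex, and preserved by multiplication by $t$. An approximate partition of unity in $A[x]$, with sum exactly $1$, now gives \eqref{small}.

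Replace the coefficients $b^0\in A^r$ of the $c_i$, including their constant terms, by indeterminates $b$. Choose a compact convex polytope $\Omega\subset\R^r$ on which the inequality holds and whose interior contains $b^0(M)$. The variety $\mathcal X=\{G(1+\phi^2)=0\}$ in the variables $b,x,\phi$ is an affine space over $\Q$, since one can solve for the constant term of $c_0$. Our data define a $K$-point of $\mathcal X$. We work over $K_0=\Q(\mathcal X)$ and specialize at the end.

For $0\leq j\leq m$ put $F_j=\Q(b,x_1,\dots,x_j)$ and $\Omega_j=\Omega\times[0,1]^j$. Let $\An_j$ be the ring of germs of real analytic functions along $\Omega_j\times[0,1]$, with last variable $\lambda$. Let $k_j\subset\Frac\An_j$ be the field of those elements which are algebraic over $F_j(\lambda)$ and whose expansion at $\lambda=0$ lies in $F_j((\lambda))$. It is a regular extension of $F_j$.

\begin{prop}\label{ind}
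For $0\leq j\leq m$ the form
$$q_j=[1,x_{j+1}(1-x_{j+1}),\dots,x_m(1-x_m)]$$
represents $1-\lambda$ over $\Frac(K_0\otimes_{F_j}k_j)$.
\end{prop}

The proof rests on two lemmas. Write $\kappa=1-\lambda$ and $x=x_j$.

\subsection{Moving a section}
Let $E\subset k_j$ be finite over $F_j(\lambda)$, and let $\EE/F_j$ be the corresponding smooth projective curve. Let $B$ be the coordinate ring over $\Q$ of
$$\Aff^{r+j-1}\times(\PP^1\setminus\{x^2+1=0\})\times(\PP^1\setminus\{\kappa^2+4=0\}).$$

\begin{lemma}\label{move}
Let $\chi(x,\lambda)$ be a smooth function supported sufficiently near $[0,1]^2$. There is $\Psi\in(B+\lambda B)[\mu]$ such that:
\begin{enumerate}
\item $\Psi=\lambda$ for $\mu=0$;
\item on $\Omega_{j-1}\times\PP^1(\R)^2\times[-2,2]$, the function $\Psi$ is arbitrarily $\mathcal C^\infty$-close to $\lambda-\mu\chi$ (near $\lambda=\infty$, after division by $\lambda$);
\item if $L$ extends $F_j$ and $\mu\in L$, then every simple root $\lambda\in L$ of $\Psi$ with $\kappa^2+4\neq0$ is the value of $\lambda$ at a point of $\EE(L)$.
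\end{enumerate}
The same holds for $j=0$, with $x$ omitted and $\Omega$ in place of $\Omega_{j-1}$.
\end{lemma}
\begin{proof}
Let $B'$ be the integral closure of $B$ in $E$. As $\An_j$ is integrally closed, $B'\subset\An_j$. This gives an analytic section of $\operatorname{Spec}B'$ near $\Omega_j\times[0,1]$, which we call the \emph{sheet}. A normal variety is locally analytically irreducible, so $B'/B$ is \'etale along the sheet. Hence $B'\otimes_B\An_j$ is a product of two rings, the first being $\An_j$.

Exactly one component $o$ of $\{\lambda=0\}$ meets the sheet. It is reduced, and its function field is $F_j$, because $E\subset F_j((\lambda))$. Consider the $B'$-module of functions with at most a simple pole along $o$ and no other pole. On the sheet it is generated by $1/\lambda$. So there are elements $\eta_\alpha$ of this module and $g_\alpha\in\An_j$ with $\sum\eta_\alpha\otimes g_\alpha=(1/\lambda,0)$.

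The expression $\lambda\Nm_{E/F_j(\lambda)}(1-\mu\sum e_\alpha\eta_\alpha)$ is a polynomial in the $\mu e_\alpha$ with coefficients in $B+\lambda B$. For $e_\alpha=\chi g_\alpha$, extended by zero, it equals $\lambda-\mu\chi$. Define $\Psi$ by taking for $e_\alpha$ elements of $B$ which are $\mathcal C^\infty$-close to $\chi g_\alpha$. Then (1) and (2) hold. Away from $\kappa^2+4=0$, the divisor $o+\dv(1-\mu\sum e_\alpha\eta_\alpha)$ on $\EE_L$ is effective. Its direct image on the affine line is the divisor of $\Psi$. This gives (3).
\end{proof}

\subsection{Witt's theorem in a family}
Let $j\geq1$. Denote the last variable of $\An=\An_{j-1}$ by $\mu$, and put $k'=k_{j-1}$ and $\mathcal R=k'\cap\An$. Let $C\subset\PP^1_{\mathcal R}\times\PP^1_{\mathcal R}$ be defined by an equation of bidegree $(2N,2N+1)$ in $(x,\lambda)$ whose value at $\mu=0$ is $\lambda(1+\kappa^2/4)^N(1+x^2)^N$. Write $C_0$ for this fibre, and $U\subset C$ for the open set $x\neq\pm i$, $\lambda\neq\infty$. Let $|C|$ be the set of complex points of $C$ over $\Omega_{j-1}\times[0,1]$. Suppose that $c$ is a smooth $\mathcal R$-point of $U$, and let $C'$ be the normalization of the component of $C_{k'}$ through $c$.

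\begin{lemma}\label{witt}
Let $t\in\OO(U)$ be positive along $c$. Suppose that on $C_0\cap U$ we have $t=\tau^2$, where $\tau\in\Q[\lambda]$ has positive real part there. Suppose also that
$$\Sigma=\{y\in|C| : y\notin U\text{ or }t(y)\in(-\infty,0]\}$$
is the disjoint union of a closed set $\Sigma^+$ and its conjugate $\Sigma^-$. Then $t$ is a norm in $k'(C')$.
\end{lemma}
\begin{proof}
Put $F=F_{j-1}$, and let $\mathcal F$ be the fraction field of the analytic germs along $\Omega_{j-1}$. The definition of $k'$ yields a descent principle: if a finite $k'(i)$-scheme has a point over $\Frac\An[i]$ and a point over $F(i)((\mu))$ which agree over $\mathcal F(i)((\mu))$, then they come from a $k'(i)$-point.

By properness, the decomposition of $\Sigma$ extends over a complex neighbourhood of $\Omega_{j-1}\times[0,1]$. Glue the trivial line bundles on the complements of $\Sigma^+$ and $\Sigma^-$ by the principal branch of $\sqrt t$. The resulting bundle $\NN$ satisfies $\NN\otimes\overline{\NN}\cong\OO$. The closed set $D=(C\setminus U)\cup\{t=0\}$ splits as $D^+\sqcup D^-$. By GAGA over a Stein compact \cite[Appendix C]{AT}, both $\NN$ and this splitting are algebraic over $\An[i]$. Moreover $\NN^2$ is the bundle $\mathcal M$ obtained by gluing along $C\setminus D$ by means of $t$.

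At $\mu=0$ the sets $D^\pm$ are the two lines $x=\pm i$, and $\NN$ is glued by $\tau$. So both are defined over $\Q(i)$. Let $L\supset\Q(i)$ be a field. The splitting of $D$ lifts uniquely to $L[[\mu]]$. Also $\Pic(C_{L[[\mu]]})\to\Pic(C_{0,L})$ is onto with uniquely divisible kernel, by the exponential on the infinitesimal neighbourhoods and Grothendieck's existence theorem. Hence $\mathcal M$ has a unique square root over $L[[\mu]]$ which lifts $\NN|_{C_0}$. Apply this with $L=F(i)$ and $L=\mathcal F(i)$. The descent principle shows first that $D^\pm$, and then that the square root $\NN$ of $\mathcal M$ in the Picard scheme of $C'$, are defined over $k'(i)$. Since $C'$ has a rational point, this class is that of a line bundle on $C'_{k'(i)}$.

Write $\dv t=Y+\overline Y$ on $C'_{k'(i)}$, with $Y$ lying over $D^+$. As $\mathcal M\cong\NN\otimes\overline{\NN}^{-1}$, we have $Y=\Xi-\overline\Xi+\dv z$ for some $\Xi$ and $z$. So $t/(z\bar z)$ is a constant. We evaluate it at $c$. The element $t(c)\in\mathcal R$ is positive and equals $\tau(0)^2$ at $\mu=0$, so it is a square in $\mathcal R$. Hence the constant is a norm.
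\end{proof}

\subsection{Proof of Proposition \ref{ind}}
Let first $j=m$. The roots of $G$ satisfy $|t|<1/3$. Reducing the binomial series of $\sqrt{1-\lambda t}$ modulo $G$ therefore gives an element of $k_m[t]/(G)$; its coefficients are algebraic because $G$ is separable over $F_m$. Put $t=1+\phi^2$ and $v=\lambda/(1+\sqrt{1-\lambda t})$. Then $(1-v)^2+(\phi v)^2=1-\lambda$.

Now assume the statement for some $j\geq1$. It holds over a finite extension $E\subset k_j$ of $F_j(\lambda)$. By specialization:
\begin{equation}\label{spec}
q_j\text{ represents }\kappa(y)\text{ over }L,\quad\text{if }L\supset K_0,\ y\in\EE(L),\ \kappa(y)\neq0,\infty .
\end{equation}
Put $\nu=1-\mu$ and $\rho=x(1-x)/(1+x^2)$.

\emph{The curve.} Fix a small $\delta>0$. Choose a smooth $\chi_0(x)$, supported near $[0,1]$, with $0\leq\chi_0\leq1+\delta$ and with $(\chi_0-1)/\rho$ smooth and positive on $\PP^1(\R)$. Choose a cutoff function $0\leq\beta(\lambda)\leq1$, supported near $[0,1+\delta]$ and equal to $1$ on a neighbourhood of it. Apply Lemma \ref{move} to $\chi=\chi_0\beta$. Below, $\approx$ indicates an error which tends to zero with the error in that lemma.

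For $e=0,1$ the restriction of $\Psi$ to $x=e$, $\lambda=1$ is close to $1-\mu$, and equals $1$ at $\mu=0$. By the analytic and formal inverse function theorems, there is $m_e\in\mathcal R$, close to $\mu$ and divisible by $\mu$, at which this restriction takes the value $\nu$. In $\Psi$ replace $\mu$ by
$$\mu+(m_0-\mu)\frac{1-x}{1+x^2}+(m_1-\mu)\frac{2x}{1+x^2},$$
and call the result $\Phi(x,\lambda)$. Then $\Phi\approx\lambda-\mu\chi$ and $\Phi(0,1)=\Phi(1,1)=\nu$. For large $N$, the function $P=\Phi\cdot(1+\kappa^2/4)^N$ is a polynomial in $\lambda$, and $P\cdot(1+x^2)^N$ defines a curve $C$ as in Section 2.3.

Let $Z\subset|C|$ be the part over $x\in\PP^1(\R)$. Over each such $x$ the polynomial $P$ has degree $2N+1$ and exactly one real root. This root is simple and close to $\mu\chi_0(x)$. So $Z\subset U$, and the real points of $Z$ form an open and closed subset. The real root over $x=1/2$ is a smooth $\mathcal R$-point $c$. The corresponding curve $C'$ is given by a simple factor of $P$ with exactly one real root. Hence $[k'(C'):k'(x)]$ is odd.

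\emph{A linear relation.} The functions $t_1=(\nu-P(x,1))/\rho$ and $w_1=(P(x,1)-P)/\kappa$ are regular on $U$, and $\nu=\rho t_1+\kappa w_1$ there. Since $\kappa$ is invertible on $C_0\cap U$, we can write $1=\mu^2e_1+\kappa e_2$ in $\OO(U)$. For any $h$, the functions
$$t=e_1t_1+\kappa h,\qquad w=w_1+\rho e_2t_1-\mu^2\rho h$$
satisfy
\begin{equation}\label{rel}
\nu=\mu^2\rho\,t+\kappa w .
\end{equation}

We first choose $h$ as an equivariant continuous function on $Z$. At the nonreal points $\kappa\notin\R$, and we require $t=2\kappa-3$. At the real points we require $t>0$ and $w>0$, with $t=1$ if $\mu=0$. This is possible at each point. If $\mu=0$, then $\kappa=w=1$. If $\mu>0$, take $h=(1+e_2t_1)/\mu^2$. On the real points $w_1$ is a difference quotient of $\Phi$, so $w_1\approx1$, and we get
$$\mu^2t=t_1+\kappa\approx\nu+\mu(1-\rho)\frac{\chi_0-1}{\rho}>0,\qquad w=w_1-\rho\approx1-\rho>0 .$$
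The inequalities are open and convex in $h$, so a partition of unity gives a continuous choice.

Let $t_0\in\Q[\lambda]$ equal $1$ at $\lambda=0$ and $-3\pm4i$ at $\kappa=\pm2i$. Choose $h_0\in\OO(U)$ for which $t=t_0$ on $C_0\cap U$. Our continuous $h$ agrees with $h_0$ where $\mu=0$. By Lemma \ref{sw} it is approximated on $Z$ by an element of $h_0+\mu\OO(U)$. We take this element as $h$ from now on.

\emph{Both $t$ and $w$ are norms in $k'(C')$.} On $C_0\cap U$ we have $t=t_0$ and $w=1/\kappa$. As $-3+4i=(1+2i)^2$ and $2i=(1+i)^2$, both have square roots as required in Lemma \ref{witt}. The set $\Sigma$ of $t$ misses $Z$, so the sign of $\Img x$ splits it.

The set $\Sigma$ of $w$ contains no real point. Near a point of $Z$ with $\Img\kappa>0$ we have $0<\arg\kappa<\arg t<\pi$. If $w\leq0$ there, then by \eqref{rel}
$$\mu^2\rho=(\nu+|w|\kappa)/t .$$
So either $\Img\rho<0$, or $\nu=w=\rho=0$. Thus $\Sigma$ meets $Z$ only over $x=0,1$, where $\rho'\neq0$, and near such a point $\Img x$ has constant sign on $\Sigma\setminus Z$. Give the point itself the sign of $-\rho'\Img\kappa$. This extends the sign of $\Img x$ to a locally constant odd function on $\Sigma$. Lemma \ref{witt} applies to both functions.

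The field $\Frac(K_0\otimes_{F_{j-1}}k')$ contains $k'(x)$, so it has an extension $L$ of odd degree containing $k'(C')$. By Lemma \ref{move}(3) and \eqref{spec}, $q_j$ represents $\kappa$ over $L$, and hence $\kappa w$. By \eqref{rel}, $q_{j-1}$ represents $1-\mu$ over $L$. Springer's theorem completes the induction. \qed

\subsection{Proof of Theorem \ref{cube}}
Choose $E\subset k_0$ for which \eqref{spec} holds with $j=0$.

\emph{Type (b).} Let $\mathcal S$ be the \'etale locus of the normalization of $\Aff^{r+1}$ in $E$. The variety $\mathcal X\times_{\Aff^r}\mathcal S$ is \'etale over $\mathcal X\times\Aff^1$, and $q_0\perp\langle\lambda-1\rangle$ is generically isotropic on it. Along the smooth divisor $\lambda=1$, a primitive zero reduces to a nontrivial zero of $q_0$. By specialization, $q_0$ is isotropic at every point of this divisor. The point of the sheet over the residue of $(b^0,1)$ is defined over the real closed residue field of $A$. By Hensel's lemma it lifts to a point of $\mathcal S(A)$ over $(b^0,1)$. So the divisor has a $K$-point over our point of $\mathcal X$, and $q$ is isotropic.

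\emph{Type (a).} Apply Lemma \ref{move} with $j=0$, $\chi=(1+\delta)\beta(\lambda)$ and $\mu=1$. We obtain an irreducible $P\in\Q[b][\lambda]$ whose leading coefficient has no zero on $\Omega$ and which has over each point of $\Omega$ exactly one real root, simple and greater than $1$. The field $L=F_0[\lambda]/(P)$ has odd degree, and $\lambda\in L$ comes from $\EE(L)$. So $q_0\perp\langle\lambda-1\rangle$ is isotropic over an odd degree compositum of $K_0$ and $L$.

No root of $P$ lies in $(-\infty,1]$. Hence the principal square root of $\lambda-1$ lies in $L\otimes_{F_0}E'$, where $E'/F_0$ is finite and generated by analytic germs along $\Omega$. As in Lemma \ref{move}, we approximate the element which is $-1$ on the sheet of $E'$ and $1$ on the other factor. This gives $\zeta\in E'$ with $\Nm\zeta\in\Q[b]$ negative on $\Omega$. By the projection formula the quaternion algebra $(\lambda-1,\Nm\zeta)$ splits over $L$. So $\langle1,-\Nm\zeta\rangle$ represents $\lambda-1$. By Springer's theorem $q_0\perp\langle1,-\Nm\zeta\rangle$ is isotropic over $K_0$. Specialize to $K$. The element $-(\Nm\zeta)(b^0)\in H(k)$ is positive on $M$, so it is a sum of $p$ squares. \qed

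\section{Sums of squares over an arbitrary ground field}

We now produce coordinates to which Theorem \ref{cube} applies. A \emph{configuration} consists of a model $W$, a finite morphism
$$(a_1,\dots,a_j,y_1,\dots,y_m):W\to(\PP^1_A)^{j+m},$$
and sections $\eta_1,\dots,\eta_r$ without common zeros on
$$\Gamma=\{a_1,\dots,a_j\in[0,\infty],\ y_1,\dots,y_m\in\PP^1(\R)\}\subset|W| .$$
Here $\eta_l$ is a section of some $\Lambda_{h_l}$, with compact support in the open set on which $h_l$ is even. Theorem \ref{cube} concerns the case $m=0$, $r=1$, $h_1=1$.

\begin{lemma}\label{exch}
Suppose that $h_1=h_2=h$, with the same $W^\circ$ and $\LL$. Suppose also that $W^\circ$ meets every curve in the $W_\xi$ on which all coordinates other than $y_1$ are constant. Then there is a new configuration in which $y_1$ is replaced by an element $a_{j+1}$ with $a_{j+1}/h$ a norm, and $\eta_1,\eta_2$ are replaced by one section of $\Lambda_1$. If $m=0$, one can add such an $a_{j+1}$ and delete $\eta_1,\eta_2$.
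\end{lemma}
\begin{proof}
The set $Z=\Gamma\cap\{\eta_3=\dots=\eta_r=0\}$ is thin and lies in $|W^\circ|$, and $h(\eta_1^2+\eta_2^2)<0$ on it. Lemma \ref{coord} gives $a_{j+1}$ which has negative real part on $Z$ and is nonconstant on the curves in question. Replace $W$ by the closure of the graph of $a_{j+1}$. The new coordinates contract no curve, so they define a finite morphism. A point of the new $\Gamma$ at which $y_1$ is real and $\eta_3,\dots,\eta_r$ vanish would lie over $Z$, which is impossible. So the new section can be taken to be $i\Img y_1/(1+|y_1|^2)$. The case $m=0$ is the same, without $y_1$.
\end{proof}

\begin{thm}\label{any}
Let $k$ be a real field with $p=p_2(k)<\infty$, and let $K$ have transcendence degree $n$ over $k$. Then every positive unit of $K$ is a sum of $2n+2p+4$ squares. In particular, $s(K)\leq p_2(K)\leq2n+2p+4$ if $K$ is nonreal. In all cases $p_2(K)\leq2^m$ whenever $2^m\geq2n+2p+4$.
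\end{thm}
\begin{proof}
Only finitely many elements of $K$ are involved at a time. So we may shrink $k$ to a countable field of Pythagoras number at most $p$, and shrink $K$ accordingly. We use the base $(H(k),M(k))$.

Let $u$ be a positive unit, and take a model on which $u$ is a morphism, finite and positive at real points. Passing $n$ times to the graph of a general pencil, we get a model $W$ with a finite morphism $(y_1,\dots,y_n)$ to $(\PP^1_A)^n$. Put $a_1=-u$. Then $\Gamma$ has no real point, and it maps with finite fibres to $M\times\PP^1(\R)^n$. By Lemma \ref{dim}, $\dim\Gamma\leq n+p$. Put $l=\lceil p/2\rceil$. A vector bundle of rank greater than the dimension has a nowhere vanishing section. So there are $n+2l+1$ sections of $\Lambda_1$ without common zeros on $\Gamma$.

Apply Lemma \ref{exch} with $h=1$, in all $n+l$ times. No $y_j$ and just one section remain. By Theorem \ref{cube} the form
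$$[-u]\perp(2n+2l+2+p+1)\langle1\rangle$$
is isotropic. It is a subform of $[-u]\perp(2n+2p+4)\langle1\rangle$. So the second summand is either universal or represents $u$ times a norm. In both cases it represents $u$.

The last assertion follows from Lemma \ref{unit}, since the sums of $2^m$ squares are closed under multiplication.
\end{proof}

\section{Case of real closed and henselian ground fields}

Here we treat all sums of squares, for all $n$. The main results are the following.

\begin{thm}\label{rc}
Let $K$ have transcendence degree $n\geq1$ over a real closed field $R$. Then $p_2(K)\leq2n$.
\end{thm}

\begin{thm}\label{hens}
Let $A_0$ be a noetherian henselian local domain of dimension $m\geq1$ with real closed residue field $R$. Let $K$ have transcendence degree $n-m$ over $\Frac A_0$, where $n\geq2$. Then $p_2(K)\leq2n$. In particular $p_2(R((x_1,\dots,x_n)))\leq2n$.
\end{thm}

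We prove them together. By \cite{Pfister} we may assume $n\geq2$, and we may take $K$ finitely generated. In Theorem \ref{rc} let $A$ be the convex hull of $\Q$ in $R$. In Theorem \ref{hens} let $A\subset A_0$ be the preimage of this convex hull. In both cases $A$ is a base of type (b). We write $W_0$ for the special fibre of a model.

In the first case $\dim W_0\leq n$. In the second case $\dim W_0<n$. Indeed, if a valuation ring $V$ of $K$ dominates $A$, then $VA_0$ dominates $A_0$. The residual transcendence degree of $V$ is at most that of $VA_0$, which is less than $n$ by Abhyankar's inequality.

\begin{lemma}\label{scale}
Let $\phi\in K^*$ be a rational function on a model $X$. After multiplying $\phi$ by a square and replacing $X$ by a model finite over it, $\phi$ is regular and invertible on $X_0$ outside a closed set of dimension less than $n$. Neither $X_0$ nor the values of $\phi$ change where $\phi$ was already regular and invertible.
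\end{lemma}
\begin{proof}
Only the first case needs proof. The valuations $v$ of $K$ centred at the generic point of an $n$-dimensional component of $X_0$ extend a Gauss valuation on a subfield of finite index. So there are finitely many, and their value group is the divisible group $v(R^*)$. Let $0=\gamma_0<\gamma_1<\cdots$ consist of $0$ and the positive values $v(\phi)$. Choose $c_j,c_j'\in R$ with
$$\gamma_{j-1}<v(c_j)<v(c_j')<\gamma_j,\qquad v(c_j')-v(c_j)=(\gamma_j-\gamma_{j-1})/2 .$$
The product $\theta=\prod(\phi+c_j)/(\phi+c_j')$ has value $-v(\phi)/2$ if $v(\phi)>0$, and value $0$ otherwise. Where $\phi$ is invertible, $\theta$ reduces to $1$. Multiply $\phi$ by $\theta^2$, and treat the negative values in the same way using $1/\phi$. Now $\phi$ is a unit for all these valuations. Apply Lemma \ref{zmt} to the closure of its graph.
\end{proof}

Let $f\neq0$ be a sum of squares. We are free to multiply it by norms. Define $s,d,e$ by
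$$2^{s-1}\leq n<2^s,\qquad d=2^{s-1}-1,\qquad n=d+e+1,$$
so that $0\leq e\leq d$. Let $Q$ be the $d$-dimensional quadric $z_0^2+\dots+z_{d+1}^2=0$ over $\Q$, and let $S$ be its symmetric square, with diagonal $Q\subset S$. A nondegenerate plane in $(d+2)\langle1\rangle$ over $K$, of determinant $g$, meets $Q$ in two points defined over $K[\sqrt{-g}]$. It thus gives a $K$-point of $S$. Since $Q\times Q\to S$ is \'etale off the diagonal, $g$ is even off the diagonal on every model mapping to $S$. The diagonal has no real points, and near the real points $S$ is identified with the Grassmannian of planes. The point of this construction is that the diagonal has dimension only $d$.

\begin{prop}\label{model}
There are a plane as above, of determinant $g$, an element $u\in K^*$ with $f/(ug)$ a norm, and a model $W$ which the plane and $u$ map finitely to $S\times\PP^1$, such that $u\in(0,\infty)$ at all real points and the fibres of $u$ on $W_0$ have dimension less than $n$.
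\end{prop}
\begin{proof}
Suppose that $K$ is real. By Lemma \ref{unit}, $f=u_0g_0$ with $u_0$ a positive unit and $g_0$ a sum of $2^s$ squares. After multiplication by the sum of two of these squares, $g_0$ is a sum of $2^s-1$ squares. Then $2^s\langle1\rangle$ is hyperbolic over $K(\sqrt{-g_0})$, so its subform $(d+2)\langle1\rangle$ is isotropic there. Hence this subform contains over $K$ a plane $\Pi$ of determinant $g_0$. If $K$ is nonreal, take any nondegenerate plane $\Pi$ and put $u_0=f/\det\Pi$.

Choose a model $X$ on which $\Pi$ is a morphism to the Grassmannian, with Pl\"ucker vector $\varpi$, and on which $u_0$ is regular and positive at real points. Write $|\cdot|^2$ for the sum of the squares of the coordinates. Let $\psi$ be a general positive definite quadratic form in $\varpi$. Apply Lemma \ref{scale} to $\phi=u_0|\varpi|^2/\psi$. Let $\beta$ be a general positive definite quadratic form on the ambient space of $X$. Then $\phi,\psi,\beta$ are invertible outside a closed set $Y\subset X_0$ of dimension at most $n-1\leq2d$.

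Let $T$ be a general square matrix of size $d+2$, whose entries are forms of large degree $2l$, close to $\beta^l\cdot\mathrm{Id}$. We use the plane $T\Pi$, with determinant $g$, and
$$u=\phi\,\psi\,\beta^{4l}/|(\textstyle\bigwedge^2T)\varpi|^2 .$$
Then $ug$ equals $f$ modulo norms, and $u$ is regular and positive at real points.

For a real plane $\Lambda$ put $C_\Lambda=\{x\in X_0(\CC):T(x)\Pi_x\subset\Lambda\}$. Work in a standard chart of the Grassmannian, with a basis of the target adapted to $\Lambda$. There $T\Pi$ is a matrix with two columns, whose entries are independent general forms plus terms not involving them. The set $C_\Lambda$ is defined by the vanishing of $2d$ entries. By Lemma \ref{gp}, for all $\Lambda$ at once, $\dim C_\Lambda\leq1$ and $C_\Lambda\cap Y$ is finite. Let $(t_{ab})$ be the remaining $2\times2$ block. The same lemma, applied to $t_{11}=0$ and then to $t_{22}=t_{12}t_{21}/t_{11}$, shows that its determinant has finitely many zeros on $C_\Lambda$. So $u$ is generically invertible on every curve in $C_\Lambda$. By Lemma \ref{coord}, after multiplying $u$ by a norm close to $1$ at real points, $u$ is nonconstant on all these curves.

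The closure of the $K$-point in $X\times S\times\PP^1$ now has finite fibres over the real points of $S\times\PP^1$. Lemma \ref{zmt} gives a model $W$, finite over $S\times\PP^1$, with the same real points.

Finally apply Lemma \ref{scale} to $u$ on $W$. Now $u$ is generically invertible on the $n$-dimensional components of $W_0$, and also on the curves contracted in $S$. By Lemma \ref{coord} we make it nonconstant on all of them, changing it little at real points. The closure of its graph is the required model.
\end{proof}

\noindent\emph{Proof of Theorems \ref{rc} and \ref{hens}.}
\emph{Step 1: the coordinates $y_j$.} Put $S_0=S$. For $1\leq j\leq n-1$ let $S_j\subset S_{j-1}\times\PP^1$ be the incidence variety of a general pencil of large degree on $S_{j-1}$, and let $y_j$ be the new coordinate. Let $I_j\subset S_j$ be the preimage of the diagonal. It has dimension $d$ and no real point. Replace $W$ by the closure of its $K$-point in $W\times_SS_{n-1}$. Each pencil lowers all positive fibre dimensions, by Lemma \ref{gp}. Therefore:
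\begin{enumerate}
\item[(i)] $(u,y_1,\dots,y_{n-1})$ is a finite morphism on $W$;
\item[(ii)] the last $d$ of the $y_j$ define a finite morphism on $I_{n-1}$.
\end{enumerate}
Passing through a nonreal point imposes two real conditions on a real hypersurface, and the real members of a pencil depend on one parameter. So the part of $I_j(\CC)$ where $y_1,\dots,y_j$ are real has dimension at most $2d-j$. For $j=n-1$ this is $d-e$. Hence:
\begin{enumerate}
\item[(iii)] some $d-e+1$ odd functions have no common zero on the part of $I_{n-1}(\CC)$ where all $y_j$ are real.
\end{enumerate}

\emph{Step 2: the first configuration.} Let $\Gamma^+\subset|W|$ be the set where all $y_j$ are real, and let $\Delta\subset\Gamma^+$ be its part over the diagonal. By (i), $\dim\Gamma^+\leq n+1$, and its subset $\{u=0,\infty\}$ has dimension at most $n-1$. We choose a section $\eta$ of
$$\Lambda_g^{2e}\oplus\Lambda_1^{d-e+1},$$
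a bundle of rank $n$. Near $\Delta$ its first $2e$ components are zero and the others are close to those given by (iii). Take a fine equivariant semialgebraic triangulation of $\Gamma^+$, compatible with the subsets just named. Let $\eta$ be affine on each simplex, zero at the real vertices, and otherwise general. Its zero set $Z$ is the union of the real points and a polyhedron of dimension at most one. It misses $\Delta$ and $\{u=0,\infty\}$.

The set $Z$ is thin. Indeed, a general positive definite quadric misses it. If $v$ is a regular function on the complement of this quadric in $W$, then $v(Z)\subset\CC$ has measure zero. By the Hartogs--Rosenthal theorem \cite{Gamelin}, $\bar v$ is on $Z$ a uniform limit of rational functions of $v$. So the Stone--Weierstrass theorem applies.

The equation $u(\zeta_1^2+\zeta_2^2)=1$ has an equivariant continuous solution on $Z$. Take $(u^{-1/2},0)$ at real points, and extend over the remaining vertices and edges, using that a complex affine conic is connected. By Lemma \ref{coord} there is $a_1$, equal to $-u$ times a norm, which is close to $-1$ on $Z$ and nonconstant on every curve contracted by $(y_1,\dots,y_{n-1})$. On the closure of its graph, $(a_1,y_1,\dots,y_{n-1})$ and the components of $\eta$ form a configuration.

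\emph{Step 3: conclusion.} Apply Lemma \ref{exch} $e$ times with $h=g$, removing $y_1,\dots,y_e$. Its hypothesis holds: on a curve considered there, the coordinate being removed varies while the last $d$ of the $y_j$ are constant, so by (ii) the curve does not lie over the diagonal. We are left with $d$ coordinates $y_j$ and $d+1$ sections of $\Lambda_1$. Apply the lemma $d$ more times with $h=1$. By Theorem \ref{cube} the form
$$[-u]\perp2e\langle g\rangle\perp2^s\langle1\rangle$$
is isotropic. The element $g$ is a product of two values of the Pfister form $2^s\langle1\rangle$, so $2^s\langle g\rangle\cong2^s\langle1\rangle$. Multiplying by $g$ and using $2e+2^s=2n$, we find that $[-f]\perp2n\langle1\rangle$ is isotropic. Hence $f$ is a sum of $2n$ squares. \qed

\begin{cor}\label{degree}
For all $n,\delta\geq1$ there is an integer $D$ with the following property. Every nonnegative polynomial of degree at most $\delta$ in $n$ variables over a real closed field is a sum of $2n$ squares of rational functions whose numerators and denominators have degree at most $D$.
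\end{cor}
\begin{proof}
Otherwise an ultraproduct of counterexamples, with $D\to\infty$, would contradict Theorem \ref{rc} and Artin's theorem.
\end{proof}

\section{Lower bounds}

\begin{prop}\label{lower}
For every real field $k$ and every $n\geq1$,
$$p_2(k(x_1,\dots,x_n))\geq2n+2-2\lceil\log_2(n+1)\rceil .$$
\end{prop}
\begin{proof}
Put $l=\lceil\log_2(n+1)\rceil$, $r=n+1-l$ and $F=k(x_1,\dots,x_l)$. The form $\bigotimes_j\langle1,1+x_j^2\rangle$ is anisotropic over $F(i)$, as one sees from the valuations at $x_j=i$. Since $r<2^l$, it has a subform $\langle1\rangle\perp q$ with $\dim q=r$. The element $q(1,x_{l+1},\dots,x_n)$ is a sum of squares. If $N$ squares suffice, the subform theorem gives $N\langle1\rangle\cong q\perp q'$ over $F$. Over $F(i)$ the form $q'$ is Witt equivalent to one of the anisotropic forms $q$ and $q\perp\langle1\rangle$. So $N\geq2r$.
\end{proof}

\begin{cor}
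Let $k$ be a real field with $p=p_2(k)<\infty$. Then
$$\liminf_{n\to\infty}\frac{p_2(k(x_1,\dots,x_n))}{n}=2,$$
and the limit exists if $k$ is real closed. If $2^j+j\leq n<2^{j+1}-p-2$, then the largest level of a nonreal field of transcendence degree $n$ over $k$ is exactly $2^{j+1}$.
\end{cor}
\begin{proof}
For the first assertion combine Proposition \ref{lower} with Theorem \ref{any} for $n=2^m-p-2$, and with Theorem \ref{rc}. Levels are powers of two, so Theorem \ref{any} gives the upper bound in the second assertion. For the lower bound take $q$ as in the last proof, with $l=j+1$ and $r=2^j+1$. The function field $F(q)$ is nonreal, of transcendence degree $2^j+j$. If $2^{j+1}\langle1\rangle$ were isotropic over it, then $q$ would be similar to a subform of $2^{j+1}\langle1\rangle$. Passing to $F(i)$ would give $2^{j+1}\geq2r$, which is false. Adjoining further variables does not change the level.
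\end{proof}

\begin{remark}
Our results leave a gap of order $\log n$ between the two bounds over a real closed field. Over a general field, $\Q$ included, we do not prove that the lower limit above is a limit. The argument of Section 4 multiplies the extra summand $(p+1)\langle1\rangle$ of Theorem \ref{cube} by $g$, and we do not know how to absorb it at bounded cost. Finally, Springer's theorem gives no control of the denominators. So we make no claim about the ring of regulous functions, for which \cite{BK} gives the bound $2^n$.
\end{remark}

\end{document}
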